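\documentclass{amsart}
\usepackage{amsthm,amssymb}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{lemma}[thrm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\cee}{\mathbb{C}}
\newcommand{\arr}{\mathbb{R}}
\newcommand{\pee}{\mathbb{P}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\db}{\bar\partial}
\newcommand{\sR}{\mathsf{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Finite Time Singularities of Pluriclosed Flow on Closed Complex Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finite time singularities of pluriclosed flow, with arbitrary initial data, on closed complex surfaces not of class VII. We prove that the torsion vanishes in every blowup limit. Unless the Aeppli class shrinks to zero, the singularity is of Type I and is modeled on one of three shrinking K\"ahler-Ricci solitons, according to the curve being contracted.
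\end{abstract}

\maketitle

\section{Introduction}

The finite time singularities of K\"ahler-Ricci flow on a closed complex surface are now understood. Unless the surface shrinks to a point, the flow contracts disjoint $(-1)$-curves or collapses the fibers of a conic bundle \cite{sw,tz}, and the curvature blows up at the Type I rate. The rate was established by Conlon, Hallgren and Ma \cite{chm} in the first case, and independently in \cite{cchz} and \cite{xz} in the second.

A complex surface need not be K\"ahler, but it always carries \emph{pluriclosed} metrics, those with $\partial\db\omega=0$. Streets and Tian \cite{st1,st2} evolve such metrics by
\begin{equation}\label{pcf}
\frac{\partial\omega}{\partial t}=\partial\partial^*\omega+\db\db^*\omega+\ii\,\partial\db\log\det(g_{i\bar j}),
\end{equation}
with the aim of geometrizing all complex surfaces \cite{geom}. Boling \cite{bol} described the locally homogeneous solutions. They become singular in finite time only on rational or ruled surfaces, and are otherwise modeled on solitons. For general initial data, the flow is immortal on minimal non-K\"ahler surfaces of nonnegative Kodaira dimension \cite{gjs}, and Streets \cite{kah} recently found its existence time on K\"ahler manifolds. On a non-minimal surface every solution becomes singular, and these results do not give the rate or the shape of the singularity.

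We determine both. Write $g$ for the Riemannian metric and $H$ for the torsion of the Bismut connection.

\begin{thrm}\label{main}
Let $\omega(t)$ solve \eqref{pcf} on a maximal interval $[0,T)$, $T<\infty$, on a closed complex surface $M$ which is not of class VII. Suppose that $[\omega(0)]\neq2\pi Tc_1(M)$ in Aeppli cohomology. Then
\[
\sup_M|Rm|\leq\frac{C}{T-t},\qquad \lim_{t\to T}\,(T-t)\sup_M|H|^2=0 .
\]
The curves whose areas tend to zero are contracted by a holomorphic map $\pi:M\to Y$, which is a blowdown of disjoint $(-1)$-curves or a conic bundle over a curve. For any $x\in M$ and $r_i\to0$, the flows $(M,r_i^{-2}g(T+r_i^2t),J,x)$, $t<0$, subconverge smoothly to a shrinking K\"ahler-Ricci soliton. It is determined by the fiber of $\pi$ through $x$:\\
1. For a $(-1)$-curve, it is the Feldman-Ilmanen-Knopf (FIK) soliton \cite{fik}.\\
2. For a smooth conic, it is the cylinder $\cee\times\pee^1$.\\
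3. For a singular conic, it is the Bamler-Cifarelli-Conlon-Deruelle (BCCD) soliton \cite{bccd}.\\
4. For a point, it is flat $\cee^2$.
\end{thrm}

Neither the metric nor the surface is assumed to be K\"ahler. The main step is the following theorem, which needs no assumption on the class or on the blowup rate.

\begin{thrm}\label{kahler}
Let $\omega(t)$ solve \eqref{pcf} on $[0,T)$, $T<\infty$, on a closed complex surface which is not of class VII. Then $g(t)$ is uniformly $\kappa$-noncollapsed at scales below $\sqrt T$. Every smooth pointed limit of flows $(M,r_i^{-2}g(t_i+r_i^2t),J,x_i)$ with $r_i\to0$ is a K\"ahler-Ricci flow.
\end{thrm}

\emph{Remark:} The class excluded in Theorem \ref{main} occurs only on del Pezzo surfaces. On class VII surfaces we obtain both theorems only under the additional hypothesis \eqref{hyp} below.

The K\"ahler proofs apply Bamler's structure theory to the flow itself, and that theory is a theory of Ricci flow. We must therefore remove the torsion first. The torsion has a bounded potential $\beta$, a $(2,0)$-form which becomes almost parallel near a singular point. If $\beta$ does not tend to zero, the flow is almost static there. A static flow cannot see a curve whose area is shrinking to zero, and this forces $\beta$ to be nearly holomorphic. Once the limits are K\"ahler, a symplectic surgery excludes Type II singularities.

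Our starting estimates are due to Streets \cite{bi,scal,kah}. The radial function of Section 4 follows Bamler \cite{bam2}, and two arguments, indicated below, come from Xu and Zhang \cite{xz}.

Section 2 collects background material. Section 3 gives estimates which hold up to the singular time, based on a new Harnack inequality. We prove Theorem \ref{kahler} in Section 4 and Theorem \ref{main} in Section 5, and close with some open questions.

\section{Background}

Throughout, $\tau=T-t$, and $c,C$ are positive constants independent of $t$.

\subsection{Evolution Equations}

Write $\omega=\ii g_{i\bar j}dz^i\wedge d\bar z^j$, $\Theta_{ki\bar l}=\partial_kg_{i\bar l}-\partial_ig_{k\bar l}$ and $\theta_i=g^{k\bar l}\Theta_{ki\bar l}$. Let $D=\nabla'+\nabla''$ be the Chern connection, to which all index notation refers. Repeated lower indices are summed in a unitary frame. The flow reads \cite{st1}
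\begin{equation}\label{flow}
\dot g_{i\bar j}=\partial_i\partial_{\bar j}\log\det g+\partial_{\bar j}\theta_i+\partial_i\bar\theta_j=-R_{k\bar ki\bar j}+\Theta_{ik\bar l}\overline{\Theta_{jk\bar l}}.
\end{equation}
Put $\Delta^C=g^{k\bar l}\partial_k\partial_{\bar l}$ and $\Box=\partial_t-\Delta^C$. For a $(1,0)$-form $\xi$ define
\[
\delta\xi=g^{k\bar l}\partial_{\bar l}\xi_k,\qquad
(\mathcal L\xi)_i=g^{k\bar l}\partial_{\bar l}(\partial_k\xi_i-\partial_i\xi_k)+\partial_i\delta\xi,
\]
and $(B\xi)_{p\bar k}=\nabla_{\bar k}\xi_p-\overline{\Theta_{ki\bar p}}\,\xi_i$. On a surface, the pluriclosed condition is $\delta\theta=|\theta|^2$.

A \emph{torsion potential} on an open set is a family of $(2,0)$-forms with $\db\beta=-\partial\omega$ and $\dot\beta=-\ii\,\partial\theta$. The second equation preserves the first. The form $\Omega=\omega+\beta+\bar\beta$ is closed and tames $J$.

\begin{lemma}[\cite{bi,kah}]\label{bochner}
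1. If $\dot\xi=\mathcal L\xi+\xi'$, then
\[\Box|\xi|^2=-|\nabla'\xi|^2-|B\xi|^2+2\re\langle\xi',\xi\rangle.\]
For a holomorphic $1$-form, $\Box|\xi|\leq0$.\\
2. If $\beta$ is a torsion potential or a holomorphic $2$-form, then $\Box|\beta|^2\leq-|D\beta|^2$ and $\Box|\beta|\leq0$. For a torsion potential, $|\nabla''\beta|=|\theta|$.\\
3. If $\chi$ is the pullback of a Hermitian metric on a closed manifold under a holomorphic map, then $\Box\log\tr_\omega\chi\leq C\tr_\omega\chi$.
\end{lemma}

These are Bochner formulas. In the first, $\mathcal L\xi_i=\nabla_k\nabla_{\bar k}\xi_i+\Theta_{ki\bar p}\nabla_{\bar k}\xi_p$, and the last term of \eqref{flow} completes the square. In the second, $\dot\beta=\nabla_k\nabla_{\bar k}\beta$.

The \emph{dilaton} is the solution $\phi\geq0$ of $\Box\phi=|\theta|^2$, $\phi(0)=0$. Fix a volume form $\Upsilon$ with Ricci form $\rho$, and set
\[
w=\log(\omega^2/\Upsilon)-2\phi,\qquad S=-\dot w,\qquad \eta=\theta+\partial\phi .
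\]
Tracing \eqref{flow} gives $\Box w=-\tr_\omega\rho$. Hence $S=s_C+2\Delta^C\phi$, where $s_C$ is the Chern scalar curvature.

\subsection{Generalized Ricci Flow}

We normalize $g=2\omega(\cdot,J\cdot)$, and write $\nabla,\Delta$ for its gradient and Laplacian. Then $\frac16|H|^2=|\theta|^2$ and $\Box=\partial_t+Z-\Delta$, where $Z$ is a multiple of the Lee vector field. Pulled back by the flow of $Z$, the pair $(g,H)$ solves generalized Ricci flow \cite{st2}. Bounds on $|Rm|+|H|^2+|\nabla H|$ therefore give the usual derivative estimates \cite{gs}. For a function $k$ let
\begin{align*}
Rc^{H,k}&=Rc-\tfrac14H^2+\nabla^2k-\tfrac12(d^*H+i_{\nabla k}H),\\
\sR&=R-\tfrac1{12}|H|^2+2\Delta\phi-|\nabla\phi|^2,\qquad dm=e^{-\phi}dV_g .
\end{align*}
By \cite{scal} and \cite[Section 2]{kah},
\begin{equation}\label{scalar}
\sR=S-|\eta|^2,\qquad \Box\sR=2|Rc^{H,\phi}|^2,\qquad \frac d{dt}\int k\,dm=\int(\Box k-\sR k)\,dm .
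\end{equation}
In particular $S\geq\sR\geq-C$ and $w\leq C$.

A \emph{conjugate heat flow} is a family of probability measures with $\frac d{dt}\int k\,d\nu=\int\Box k\,d\nu$ for all $k$. Write $d\nu=(4\pi\tau)^{-2}e^{-f}dm$, where for the moment $T$ is any later time. By \cite[Section 3]{scal},
\begin{equation}\label{feq}
(\partial_t+Z)f=-\Delta f+|\nabla f|^2+2\langle\nabla\phi,\nabla f\rangle-\sR+2/\tau,
\end{equation}
and the entropy $\mathcal W=\int\big(\tau(|\nabla f|^2+\sR)+f+2\phi-4\big)d\nu$ satisfies
\begin{equation}\label{entropy}
\frac{d\mathcal W}{dt}=2\tau\int\Big|Rc^{H,f+\phi}-\frac g{2\tau}\Big|^2d\nu .
\end{equation}

We use two results on Ricci flow. Here $\mu$ is Perelman's entropy.

\begin{thrm}[{\cite[Section 2]{bam2}, \cite[Appendix A]{bam3}}]\label{bamler}
Let $(N^4,g(t))$ be a complete nonflat ancient Ricci flow with bounded curvature and $\mu(g(t),r^2)\geq-C$ for all $t,r$. For some $L_i\to\infty$, the metrics $L_i^{-1}g(-L_i)$ converge, smoothly on the regular part, to a gradient shrinking soliton on a complete orbifold with isolated singularities. The limit is not flat $\arr^4$.
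\end{thrm}

\begin{thrm}[\cite{bccd,lw}]\label{list}
A smooth complete shrinking gradient K\"ahler-Ricci soliton of complex dimension two is a del Pezzo surface, flat $\cee^2$, the FIK soliton on the one point blowup of $\cee^2$, the cylinder $\cee\times\pee^1$, or the BCCD soliton on the one point blowup of $\cee\times\pee^1$.
\end{thrm}

\subsection{The Limiting Class}

When $M$ is non-K\"ahler, let $q:M\to M_0$ be the map to its minimal model.

\begin{prop}\label{contraction}
There are a holomorphic map $\pi:M\to Y$ and a pluriclosed metric $\omega_Y$ such that $\chi=\pi^*\omega_Y$ represents $[\omega(0)]-2\pi Tc_1(M)$, and one of the following holds.\\
(i) $\pi$ blows down a finite, possibly empty, set $E$ of disjoint $(-1)$-curves.\\
(ii) $Y$ is a curve, and each fiber is a smooth rational curve or a pair of $(-1)$-curves meeting once.\\
(iii) $Y$ is a point.\\
If $M$ is K\"ahler then $d\chi=0$. Otherwise (i) holds, and $d\chi$ is pulled back from $M_0$.
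\end{prop}

\begin{proof}
If $M$ is K\"ahler, then $[\omega(0)]$ contains a K\"ahler form \cite[Lemma 2.1]{kah}. The statement is then the description of limiting classes of K\"ahler-Ricci flow \cite{sw,tz,xz}.

Suppose $M$ is non-K\"ahler. A curve whose area tends to zero has $K_M\cdot C<0$. Since $M$ is not rational or ruled, these are disjoint $(-1)$-curves contracted by $q$. Let $\pi$ blow them down.

Over a ball in $M_0$ we have $H^1(K_M)=0$, and the de Rham group $H^2$ is spanned by exceptional curves. A pluriclosed $(1,1)$-form there is thus the $(1,1)$-part of a closed form, which is a combination of Chern forms of these curves plus an exact form. Cutting off the primitive, we can represent the limiting class by a pullback from $M_0$ plus Chern forms of exceptional curves. The class vanishes on $E$, so this representative can be taken to be $\pi^*\kappa$, with $d\kappa$ pulled back from $M_0$.

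The form $\kappa$ has positive integral on every curve in $Y$. By \cite{lam}, $Y$ has an exact real $(1,1)$-form $\gamma$ which is $\partial\db$-cohomologous to a nonzero positive current. Then $\int\kappa\wedge\gamma=\int\omega(0)\wedge\pi^*\gamma>0$. For large $s$, the form $\kappa+s\gamma$ has positive square and pairs positively with a fixed pluriclosed metric and with every curve. Buchdahl's criterion \cite{buc} says that such a form becomes positive after adding some $\ii\,\partial\db k$. This gives $\omega_Y$.
\end{proof}

\section{Estimates up to the Singular Time}

\subsection{The Torsion Potential}

\begin{lemma}\label{patch}
Let $p:M\to N$ be a holomorphic map to a closed Hermitian manifold with $|dp|_{g(t)}\leq C$, and let $\{N_a\}$ be a finite open cover of $N$. Suppose $k_a$ are initially bounded subsolutions of $\Box$ on $p^{-1}(N_a)$, with $|k_a-k_b|\leq C_0$ on overlaps. Then $k_a\leq C$.
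\end{lemma}

\begin{proof}
Choose cutoffs $0\leq\zeta_a\leq1$ supported in $N_a$ so that the sets $\{\zeta_a=1\}$ cover $N$. At each point, the largest of the functions $k_a+(C_0+1)\zeta_a\circ p$ has $\zeta_a\circ p>0$. Since $|\Box(\zeta_a\circ p)|\leq C$, the maximum principle applies to their maximum.
\end{proof}

\begin{prop}\label{beta}
Suppose $M$ is not of class VII. If $M$ is non-K\"ahler, then for any metric $\omega_{M_0}$ on $M_0$,
\begin{equation}\label{hyp}
\omega(t)\geq c\,q^*\omega_{M_0}.
\end{equation}
In all cases $\phi\leq C$, and near each fiber of $\pi$ there is a torsion potential with $|\beta|\leq C$. It is defined globally if $M$ is K\"ahler.
\end{prop}

\begin{proof}
If $M$ is K\"ahler, the $\partial\db$-lemma gives a global $\beta$, and $\Box(\phi+|\beta|^2)\leq0$.

Otherwise $M_0$ is a Kodaira or properly elliptic surface. To prove \eqref{hyp} we may pass to a finite unramified cover, and so assume that $M_0$ is a principal elliptic bundle over a curve of positive genus \cite{bhpv,wall}. Let $p$ be the map from $M$ to this curve. The holomorphic $1$-forms of the curve have no common zero, so $|dp|\leq C$ by Lemma \ref{bochner}. Local trivializations give holomorphic fiber forms $\xi_a$ whose differences are pulled back from the curve. Lemma \ref{patch} bounds $|\xi_a|$, which proves \eqref{hyp}.

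Now cover $M_0$ by balls. Since $H^1(K_M)=0$ over each ball, there are torsion potentials $\beta_a$ on their preimages. The differences $\beta_a-\beta_b$ are holomorphic and independent of time, hence pulled back from $M_0$. After shrinking the balls they are bounded, by \eqref{hyp}. Apply Lemma \ref{patch} first to $|\beta_a|$ and then to $\phi+|\beta_a|^2$.
\end{proof}

From here on, the assumption that $M$ is not of class VII is used only through \eqref{hyp}.

\subsection{A Harnack Inequality}

We use the reduction of \cite{bi,kah}. By Proposition \ref{contraction} there is a $(1,0)$-form $\alpha_0$ such that
\begin{equation}\label{decomp}
g_{i\bar j}=\chi_{i\bar j}+\tau\rho_{i\bar j}+\partial_{\bar j}\alpha_i+\partial_i\bar\alpha_j+\partial_i\partial_{\bar j}\psi
\end{equation}
holds at $t=0$ with $\alpha=\alpha_0$ and $\psi=0$. Put $\alpha=\alpha_0+\int_0^t\theta+\partial k$, where the complex function $k$ solves the inhomogeneous heat equation $\dot k=\delta\alpha$, $k(0)=0$. Put $\psi=\int_0^t(w+2\phi)-2\re k$. Then \eqref{decomp} holds for all $t$. With $a=2\re\delta\alpha$,
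\begin{equation}\label{reduced}
\begin{gathered}
\dot\alpha=\theta+\partial\delta\alpha=\mathcal L\alpha+\hat\theta,\qquad \dot\psi=w+2\phi-a,\\
\Box(\psi+\tau w)=\tr_\omega\chi+2\phi-2 .
\end{gathered}
\end{equation}
Here $\hat\theta_i=g^{k\bar l}(\partial_k\chi_{i\bar l}-\partial_i\chi_{k\bar l})$. It vanishes if $M$ is K\"ahler and is bounded by \eqref{hyp} otherwise. Lemma \ref{bochner} then gives $|\alpha|\leq C$.

The next estimate is akin to the Bamler-Zhang bound for the Laplacian of a solution to the heat equation \cite{bz}, and to the monotone scalar curvatures of \cite{scal}.

\begin{lemma}\label{harnack}
For all $\lambda\geq1$ we have $S+\lambda a\geq-C\lambda^2$. Consequently $\psi\leq C\sqrt{1+|w|}$.
\end{lemma}

\begin{proof}
Let $\rho_t=\rho-\ii\,\partial\db w$. Then $S=\tr_\omega\rho_t$ and $\dot g_{i\bar j}=-(\rho_t)_{i\bar j}+\partial_{\bar j}\eta_i+\partial_i\bar\eta_j$. Differentiating $S$ and $a$ in time gives
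\[
\Box S=-\langle\dot g,\rho_t\rangle=|\dot g|^2-2\re\langle\dot g,\nabla''\eta\rangle,\qquad
\Box a=-2\re\langle\dot g,\nabla''\alpha\rangle+2|\theta|^2 .
\]
Differentiating $\theta$ and using $\dot\phi=\delta\eta$ gives $\dot\eta_i=(\mathcal L\eta)_i-\dot g_{p\bar k}\Theta_{ki\bar p}$. For $\xi=\eta+\lambda\alpha$, Lemma \ref{bochner} therefore yields
\[
\Box|\xi|^2=-|\nabla'\xi|^2-|B\xi|^2-2\re\langle\dot g,\nabla''\xi-B\xi\rangle+2\lambda\re\langle\hat\theta,\xi\rangle .
\]
Combining these,
\begin{align*}
\Box(S+\lambda a-|\xi|^2)&=|\nabla'\xi|^2+|B\xi-\dot g|^2+2\lambda|\theta|^2-2\lambda\re\langle\hat\theta,\xi\rangle\\
&\geq-|\eta|^2-C\lambda^2 .
\end{align*}
Since $\phi$ is bounded, $\Box(C'\phi-\phi^2)\geq|\eta|^2$ for large $C'$. The maximum principle gives the first claim.

It follows that $\partial_t(\lambda\psi+w)=\lambda(w+2\phi)-(S+\lambda a)\leq C\lambda^2$. Thus $\psi\leq C\lambda+|w|/\lambda$ at every point, and we take $\lambda=\sqrt{1+|w|}$.
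\end{proof}

\begin{prop}\label{schwarz}
We have $\omega(t)\geq c\chi$ on $M\times[0,T)$.
\end{prop}

\begin{proof}
Case (iii) is trivial. Otherwise let $u\geq0$ solve $\Box u=\tr_\omega\chi$, $u(0)=0$. By Lemma \ref{bochner} and \eqref{reduced},
\[
\tr_\omega\chi\leq Ce^{Cu},\qquad u\leq\psi+C .
\]
It suffices to bound $u$. Let $N$ be the preimage of small coordinate balls around the critical values of $\pi$. On $N$ we have $\Box(u+C|z|^2)\leq0$, where $z$ is the coordinate on $Y$. So it suffices to bound $u$ outside $N$.

In case (i), outside $N$ we have $c\Upsilon\leq\chi^2\leq C(\tr_\omega\chi)^2\omega^2$, so $|w|\leq C(1+u)$. Lemma \ref{harnack} gives $u\leq C\sqrt{1+u}$, and we are done.

In case (ii), let $u^*(t)=1+\sup_{M\times[0,t]}u$, and let $F$ be a fiber outside $N$. The density $\varpi$ of $\omega|_F$ with respect to $\omega(0)|_F$ is comparable to $e^w\tr_\omega\chi$. Hence $\varpi\leq e^{Cu^*}$. The area of $F$ is $4\pi\tau$, so $\varpi\geq c\tau$ at some point of $F$. At that point $|w|\leq C(u^*+|\log\tau|)$, and therefore
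\[\psi\leq C\sqrt{u^*+|\log\tau|}.\]

On $F$, equation \eqref{decomp} reads $\omega=\tau\rho+dA+\ii\,\partial\db\psi$, with $A=\ii(\bar\alpha-\alpha)$ and $|A|_{\omega(0)|_F}^2\leq C\varpi$. Use Green's formula for $\omega(0)|_F$, as in \cite{kah}, and let $d$ be the distance to the pole. It bounds the oscillation of $\psi$ on $F$ by
\[C+C\sup\int_F\big(|\log d|\,\varpi+d^{-1}\sqrt\varpi\big)\,\omega(0),\]
the supremum being over the pole. For large $C'$, the region $d<e^{-C'u^*}$ contributes at most $C$. The rest contributes at most $C\tau u^*+C\sqrt{\tau u^*}$, by Cauchy-Schwarz.

For $t$ near $T$ we conclude that $u^*\leq\frac12u^*+C\sqrt{u^*+|\log\tau|}$. So $u^*\leq C\sqrt{1+|\log\tau|}$, and $\tr_\omega\chi\leq C\tau^{-1/2}$. This is integrable in time, so $u\leq C$.
\end{proof}

In particular $\pi$ is uniformly Lipschitz, and $|\Box(k\circ\pi)|\leq C$ for each smooth function $k$ on $Y$.

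\subsection{Heat Kernels}

Let $K(x,t;y,s)$ be the heat kernel of $\Box$ with respect to $dm_s(y)$, and put $d\nu_{x,t;s}=K(x,t;\cdot,s)\,dm_s$. The following estimates adapt standard ones for Ricci flow; compare \cite{hn,bam1,li}.

\begin{lemma}\label{kernel}
1. $\mu(g(t),r^2)\geq-C$ for $r^2\leq T$.\\
2. $K\leq C(t-s)^{-2}$ and $\int K(\cdot,t;y,s)\,dm_t\leq C$.\\
3. If $\Box h=0$ on $[s,t]$, then $\Box|\nabla h|\leq0$ and $|\nabla h(t)|\leq(t-s)^{-1/2}\sup|h(s)|$.\\
4. Let $\nu=\nu_{x,t;s}$ and $\bar k=\int k\,d\nu$. Then
\[
\int|k-\bar k|\,d\nu\leq4\sqrt{t-s}\int|\nabla k|\,d\nu,\qquad
\int e^{k-\bar k}d\nu\leq e^{(t-s)\sup|\nabla k|^2}.
\]
\end{lemma}

\begin{proof}
By \eqref{entropy}, $\mathcal W$ is bounded below at all times and all scales $r^2\leq T$. In terms of $f+\phi$, it is Perelman's functional plus $\int(\phi-\frac1{12}r^2|H|^2)\,d\nu$. Since $\phi$ is bounded, this proves 1.

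The same logarithmic Sobolev inequalities give the Nash inequality
\[\|k\|_2^3\leq C\|k\|_1\int\big(|\nabla k|^2+(\sR+C)k^2\big)dm .\]
By \eqref{scalar}, $\int k^2dm$ decreases at the rate $\int(2|\nabla k|^2+\sR k^2)\,dm$ along the heat equation, and also along its conjugate run backward. Both equations keep the $L^1$ norm bounded. Nash's argument gives 2.

Item 3 follows from $\Box|\nabla h|^2=-2|\nabla^2h|^2-\frac12H^2(\nabla h,\nabla h)$ and $\Box h^2=-2|\nabla h|^2$. For 4, extend $k$, and any $h$ with $|h|\leq1$, by the heat equation from time $s$. Integrate $\Box(kh)=-2\langle\nabla k,\nabla h\rangle$ and $\Box e^k=-|\nabla k|^2e^k$ against the kernel and use 3.
\end{proof}

A \emph{terminal kernel} $\nu_t$ is a limit of measures $\nu_{x_i,t_i;t}$ with $t_i\to T$. Such limits exist along subsequences, smoothly on $M\times[0,T)$, and they inherit items 2 and 4. The entropy of $\nu_{x_i,t_i;t}$ tends to $\phi(x_i,t_i)$ as $t\to t_i$. So $\mathcal W\leq C$ for a terminal kernel, and
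\begin{equation}\label{bounds}
f\geq-C,\qquad\int\big(\tau|\nabla f|^2+\tau|\sR|+f\big)d\nu_t\leq C .
\end{equation}
Integrating \eqref{entropy} and the equations for $\phi$ and $\phi^2$ gives
\begin{equation}\label{finite}
\int_0^T\!\!\int\Big(\tau\Big|Rc^{H,f+\phi}-\frac g{2\tau}\Big|^2+|H|^2+|\nabla\phi|^2\Big)d\nu_t\,dt<\infty .
\end{equation}
The integrals of $\phi$ and $\phi^2$ against $\nu_t$ converge as $t\to T$. By \eqref{finite} and item 4, there is a constant $\phi_\infty$ with $\int|\phi-\phi_\infty|^2d\nu_t\to0$. Finally, if $\pi(x_i)\to y$, Proposition \ref{schwarz} gives
\begin{equation}\label{conc}
\int d_Y(\pi(\cdot),y)^2d\nu_t\leq C\tau .
\end{equation}

\section{Vanishing of the Torsion}

Fix a terminal kernel $\nu$, and let $y$ be as in \eqref{conc}. In case (i), choose coordinates $z^1,z^2$ near $y$ and put $\sigma=\pi^*(dz^1\wedge dz^2)$. Let $\zeta$ be the pullback of a cutoff function which equals $1$ near $y$ and has small support. In cases (ii) and (iii), put $\sigma=0$ and $\zeta=1$.

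For $\lambda\in\cee$ set $\beta_\lambda=\zeta(\beta-\lambda\sigma)$. The form $\beta-\lambda\sigma$ is again a torsion potential, and $|\sigma|+|\nabla\zeta|+|\Box\zeta|\leq C$. So Lemma \ref{bochner} gives
\begin{equation}\label{cutoff}
\begin{aligned}
\Box|\beta_\lambda|^2&\leq-c\big(|D\beta_\lambda|^2+\zeta^2|\theta|^2\big)+C(1+|\lambda|^2),\\
\Box|\zeta\sigma|^2&\leq-c|D(\zeta\sigma)|^2+C .
\end{aligned}
\end{equation}

\begin{prop}\label{approx}
For every $\epsilon>0$ there are $t<T$ and $\lambda\in\cee$ with
\[\int|\beta_\lambda|^2d\nu_t+(1+|\lambda|^2)(T-t)<\epsilon .\]
\end{prop}

By \eqref{cutoff}, the integral $\int|\beta_0|^2d\nu_t$ has a limit $b^2$ as $t\to T$, and $\int_0^T\!\int|D\beta_0|^2d\nu\,dt<\infty$. If $b=0$ the proposition holds with $\lambda=0$. Until its proof is complete we assume $b>0$.

\subsection{The Flow is Almost Static}

Take any $r_j\to0$ and consider the rescaled flows $r_j^{-2}g(T+r_j^2t)$, for which $\tau=-t$. Convergence or boundedness in $L^p$ will refer to the measure $d\nu_t\,dt$ on $M\times I$, for each compact $I\subset(-\infty,0)$.

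The quantities $H$, $\nabla\phi$, $D\beta_0$ and $Rc^{H,f+\phi}-g/2\tau$ tend to zero in $L^2$, and $\nabla f$ is bounded in $L^2$. By Lemma \ref{kernel}, $|\beta_0|^2\to b^2$ in $L^2$. Let
\[W=\lim_{t\to T}\mathcal W-2\phi_\infty,\qquad\varrho=4\tau(f-W).\]
The next lemma says that $\varrho$ behaves like the squared radius on a static cone.

\begin{lemma}\label{static}
The functions $S$, $\partial_t\varrho$, $|\nabla\varrho|^2-4\varrho$ and $\Delta\varrho-8$ tend to zero in $L^1$.
\end{lemma}

\begin{proof}
Call a sequence of functions \emph{negligible} if it has the form $\operatorname{div}X+k$, with $X\to0$ in $L^2$ and $k\to0$ in $L^1$. Integrating by parts, its integral against $d\nu\,dt$ tends to zero.

The curvature of $K_M$ is the Chern-Ricci form, up to a constant. Tracing the exterior derivative of $\operatorname{Im}\langle D\beta_0,\beta_0\rangle$ therefore shows that $|\beta_0|^2s_C$ is negligible. Since $\sR=s_C+2\Delta^C\phi-|\eta|^2$, so is $|\beta_0|^2\sR$. We also have
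\[\sR=\tr Rc^{H,\phi}+\tfrac16|H|^2+\Delta\phi-|\nabla\phi|^2 ,\]
and $Rc^{H,\phi}$ is bounded in $L^2$ by \eqref{scalar} and \eqref{bounds}. Hence $(b^2-|\beta_0|^2)\sR$ is negligible as well.

As $b>0$ and $\sR\geq-Cr_j^2$, we conclude that $\sR\to0$ in $L^1$. Then $S\to0$ in $L^1$ too. By \eqref{scalar}, $\int\sR\,d\nu_t$ is nondecreasing, so it tends to zero for each $t$. It follows that $Rc^{H,\phi}\to0$ in $L^2$. Subtracting this from $Rc^{H,f+\phi}-g/2\tau$ gives
\[\nabla^2f-g/2\tau\to0\quad\text{in }L^2 .\]

Taking the trace, $\Delta\varrho-8\to0$. Also
\[\tau\int|\nabla f|^2d\nu_t=\tau\int(\Delta f-\langle\nabla\phi,\nabla f\rangle)\,d\nu_t\to2\quad\text{in }L^1(I).\]
By the definition of $\mathcal W$, the mean of $f-\tau|\nabla f|^2$ then tends to $W$ in $L^1(I)$. Its gradient is $-2\tau(\nabla^2f-g/2\tau)\nabla f$, which tends to zero in $L^1$. By Lemma \ref{kernel}, $f-W-\tau|\nabla f|^2\to0$ in $L^1$. This is the claim for $|\nabla\varrho|^2$. Finally \eqref{feq} gives $\partial_tf-|\nabla f|^2\to0$ in $L^1$, and so $\partial_t\varrho\to0$.
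\end{proof}

Let $d\tilde m=e^{-2\phi}dV_g$, so that $\partial_t\,d\tilde m=-S\,d\tilde m$. For $k\in C_c^\infty(\arr)$ put $Lk(s)=4sk''(s)+8k'(s)$. For $t\in I$, the measures $\tilde m$ and $\nu$ are comparable on the support of $k(\varrho)$. Thus, in total variation on $M\times I$,
\begin{equation}\label{tv}
\partial_t\big(k(\varrho)\,d\tilde m\big)\to0,\qquad\big(\Delta(k(\varrho))-(Lk)(\varrho)\big)d\tilde m\to0 .
\end{equation}

\subsection{Shrinking Divisors}

We return to the unscaled flow and define a function $v$ with logarithmic poles along a divisor of area at most $C\tau$.

In case (i), let $v=\log(\chi^2/\Upsilon)-w$, with divisor $E$. In case (ii), let $v$ be the pullback of $\log|s_y|^2$, where $s_y$ is the canonical section of $\mathcal O(y)$; the divisor is the fiber over $y$. In both cases $|\partial_tv|\leq|S|$ off the divisor. By the Poincar\'e-Lelong formula and Proposition \ref{schwarz},
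\[(\Box v)\,dm=-d\gamma_t+O(1)\,dm ,\]
where $\gamma_t$ is a nonnegative measure on the divisor of mass at most $C\tau$.

Put $\tau_l=2^{-l}T$ and $t_l=T-\tau_l$. Let $G_l$ be the heat potential of the part of $\gamma$ in the time interval $[t_l,t_{l+1}]$:
\[
G_l(x,t)=\int_{[t_l,t_{l+1}]\cap[0,t]}\int K(x,t;\cdot,s)\,d\gamma_s\,ds .
\]
Then $v=v_0-\sum G_l$ with $|\Box v_0|\leq C$. By Lemma \ref{kernel}, $|\nabla v_0|\leq C$ for $t\geq T/2$. The same lemma and Minkowski's inequality give
\begin{equation}\label{green}
\int\big(G_l+G_l^{3/2}\big)dm\leq C\tau_l^2,\qquad|\nabla G_l|\leq C\tau_l^{-1/2}\ \text{ for }t\geq t_{l+3}.
\end{equation}
For the second bound we use that $G_l\leq C$ at time $t_{l+2}$. The integral $\int G_l\,d\nu_t$ increases to a constant $a_l\leq C$, which it attains for $t\geq t_{l+1}$. Moreover
\begin{equation}\label{drop}
\int v\,d\nu_{t_l}-\int v\,d\nu_{t_{l+1}}=a_l+O(\tau_l).
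\end{equation}

\begin{lemma}\label{invisible}
We have $a_l\to0$.
\end{lemma}

\begin{proof}
Given $l_j\to\infty$, rescale with $r_j^2=\tau_{l_j}$. Subtract a constant from $v$ so that $\int v\,d\nu_{-1}=0$.

Let $\epsilon$ be a power of $2$. On $[-\epsilon,-\epsilon/2]$, collect the three most recent terms $G_l$ into a function $G$. By \eqref{green},
\begin{equation}\label{split}
v=h-G,\quad|\Box h|\leq Cr_j^2,\quad|\nabla h|\leq C\epsilon^{-1/2},\quad\int(G+G^{3/2})\,dm\leq C\epsilon^2 .
\end{equation}
By \eqref{drop} and Lemma \ref{kernel}, $v$ and $h$ are bounded in $L^{3/2}(\nu_t)$, uniformly in $j$ and locally uniformly in $t$.

For $k\in C_c^\infty(\arr)$ define $\mathcal V_j(k,t)=\int v\,k(\varrho)\,d\tilde m_t$. Let $\vartheta_N$ be a smooth bounded function equal to the identity on $[-N,N]$, with $|\vartheta_N'|\leq1$ and $|\vartheta_N''|\leq C/N$. By \eqref{tv} and $|\partial_tv|\leq|S|$, the time derivative of $\int\vartheta_N(v)k(\varrho)\,d\tilde m$ tends to zero in $L^1(I)$. The $L^{3/2}$ bound lets us send $N\to\infty$. So along a subsequence, $\mathcal V_j(\cdot,t)$ converges to a signed Radon measure $\mathcal V$ on $\arr$ which does not depend on $t$. Since $\varrho\geq-C\tau$, it is supported in $[0,\infty)$.

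Next, $\Box\vartheta_N(h)=O(r_j^2)+O(1/\epsilon N)$. Integrate this against $k(\varrho)\,d\tilde m$, move the Laplacian onto $k(\varrho)$, and use \eqref{tv}. The terms containing $Z$ or $\nabla\phi$ tend to zero. Letting $j\to\infty$ and then $N\to\infty$, we find
\[
\Big[\int h\,k(\varrho)\,d\tilde m\Big]_{-\epsilon}^{-\epsilon/2}-\int_{-\epsilon}^{-\epsilon/2}\!\!\int h\,(Lk)(\varrho)\,d\tilde m\,dt\to0 .
\]
By \eqref{split}, replacing $h$ with $v$ changes the spatial integrals by $O(\epsilon^2)$, with a constant depending only on $k$. Hence $\frac\epsilon2\mathcal V(Lk)=O(\epsilon^2)$. Letting $\epsilon\to0$ gives $\mathcal V(Lk)=0$. As a distribution, $\mathcal V$ thus solves $s\mathcal V''=0$, and so it is a multiple of $s\,ds$ on $[0,\infty)$.

Finally, $d\nu_t=(4\pi\tau)^{-2}e^{-W-\varrho/4\tau}e^\phi\,d\tilde m$. We have $\phi\to\phi_\infty$ in measure, and $\nu_t(\varrho>N)\leq C\tau/N$ by \eqref{bounds}. So $\int v\,d\nu_t$ converges to a fixed multiple of $\tau^{-2}\int_0^\infty e^{-s/4\tau}s\,ds$. This is independent of $\tau$, and $a_{l_j}\to0$ by \eqref{drop}.
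\end{proof}

\begin{proof}[Proof of Proposition \ref{approx}]
In case (iii) we have $\int\omega^2\leq\int\Omega^2=C\tau^2$, and this bound is scale invariant. By \eqref{bounds} and \eqref{tv}, for a suitable $k$ the integral $\int k(\varrho)\,d\tilde m_t$ has a positive subsequential limit which does not depend on $t$. This is a contradiction when $\tau$ is small. So $b>0$ is impossible.

In the other cases put $c_l=\int v\,d\nu_{t_l}$. By \eqref{drop} and Lemma \ref{invisible}, $c_l=o(l)$. In case (ii), Jensen's inequality and \eqref{conc} give $c_l\leq\log\tau_l+C$, as in \cite{xz}. Again $b>0$ is impossible.

It remains to treat case (i). Fix $N\geq3$ and let $t\in[t_l,t_{l+1}]$. For large $l$, the function $v_0-\sum_{n\leq l-N}G_n$ has gradient at most $C2^{-N/2}\tau_l^{-1/2}$. The remaining terms $G_n$ are nonnegative and tend to zero in $L^1(\nu_t)$ as $l\to\infty$. Since $N$ is arbitrary, Lemma \ref{kernel} shows that $e^{v-c_l}\to1$ in $L^p(\nu_t)$ for every $p<\infty$, uniformly in such $t$.

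The function $|\sigma|^2e^{2\phi-v}$ is the pullback of a smooth positive function near $y$. By \eqref{conc}, there are constants $\lambda_l=e^{o(l)}$ such that $\sigma_l=\lambda_l\zeta\sigma$ satisfies $|\sigma_l|\to1$ in each $L^p(\nu_t)$. In particular $\lambda_l^2\tau_l\to0$. Integrating \eqref{cutoff} over $[t_l,t_{l+1}]$, we find times $t$ in these intervals at which
\[\tau\int\big(|D\sigma_l|^2+|D\beta_0|^2\big)d\nu_t\to0 .\]
By Lemma \ref{kernel}, there are bounded constants $b_l$ with $\langle\beta_0,\sigma_l\rangle-b_l\to0$ in $L^1(\nu_t)$. Since $K_M$ is a line bundle, $\beta_0-b_l\sigma_l\to0$ in measure. It is bounded in $L^4(\nu_t)$, so it tends to zero in $L^2(\nu_t)$. Take $\lambda=b_l\lambda_l$ with $l$ large.
\end{proof}

We can now prove Theorem \ref{kahler}.

\begin{proof}[Proof of Theorem \ref{kahler}]
Noncollapsing follows from Lemma \ref{kernel} by Perelman's argument. Suppose a limit has nonzero torsion. After moving the base points, we may assume that $|\theta|\geq c/r_i$ on a backward parabolic neighborhood of $(x_i,t_i)$ of size $cr_i$, on which the geometry is bounded at scale $r_i$. Necessarily $t_i\to T$.

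Pass to a subsequence along which $\nu_{x_i,t_i;t}$ converges to a terminal kernel $\nu$ and $\pi(x_i)\to y$. For a time of order $r_i^2$, half the mass of $\nu_{x_i,t_i;s}$ stays in this neighborhood, where $\zeta=1$. Hence, for any fixed $t<T$ and $\lambda$, \eqref{cutoff} gives
\[
c\leq\limsup_i\int_t^{t_i}\!\!\int\zeta^2|\theta|^2d\nu_{x_i,t_i;s}\,ds\leq C\int|\beta_\lambda|^2d\nu_t+C(1+|\lambda|^2)(T-t).
\]
This contradicts Proposition \ref{approx}.
\end{proof}

\section{Blowup Limits}

From now on we are in case (i) or (ii). For $y\in Y$, let $U$ be the preimage of a small coordinate ball around $y$. It carries the symplectic form $\Omega=\omega+\beta+\bar\beta$, which has bounded norm. The group $H_2(U)$ is generated by the curves in $\pi^{-1}(y)$, so
\begin{equation}\label{class}
[\Omega]=2\pi\tau\,c_1\quad\text{on }U .
\end{equation}

\subsection{Limits Below the Type I Scale}

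\begin{lemma}\label{small}
Let $s_i\to T$ and $r_i^2/(T-s_i)\to0$. Let $N$ be a connected K\"ahler surface, not necessarily complete, which is a smooth limit of open subsets of $(M,r_i^{-2}g(s_i),J)$. Then:\\
1. $c_1(N)$ vanishes on every closed oriented real surface in $N$.\\
2. $N$ is not a flat cone $(\cee^2\setminus\{0\})/\Gamma$, with $\Gamma\subset U(2)$ nontrivial and acting freely on $S^3$.
\end{lemma}

\begin{proof}
Since $\pi$ is uniformly Lipschitz, we may assume that the images in $Y$ of each compact subset of $N$ converge to one point $y$. A fixed closed surface in $N$ has $\Omega$-area $O(r_i^2)$, so \eqref{class} proves 1.

Suppose $N$ is a cone as in 2. The forms $r_i^{-2}\beta$ are bounded and $\db\beta=-\partial\omega$, so they subconverge smoothly to a bounded holomorphic form. This form is constant. Thus $r_i^{-2}\Omega$ converges to a nonzero constant self-dual $\Gamma$-invariant form. After an orthogonal change of coordinates, this is a multiple of the standard symplectic form and $\Gamma$ is still unitary. Fix $i$ large. By Moser's argument, $U$ contains a hypersurface $\Sigma$ with a neighborhood symplectomorphic to that of a round sphere in $\cee^2/\Gamma$ of radius comparable to $r_i$.

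\emph{Step 1: A closed model.} The set $U$ embeds holomorphically in the blowup $X$ of $\pee^1\times\pee^1$ at $k\in\{0,1\}$ points, missing a smooth fiber $F$ of a ruling. The map $\pi$ extends to $X$, with target $\pee^1\times\pee^1$ in case (i) and $\pee^1$ in case (ii).

Since $X$ is del Pezzo, it has a K\"ahler form $\Omega_X\in2\pi\tau c_1(X)$. By \eqref{class}, $\Omega-\Omega_X=dA$ on $U$. On the target, choose a cutoff $\zeta$ supported in the coordinate ball and equal to $1$ near $y$. Choose also a closed semipositive $(1,1)$-form $\kappa$ which vanishes near $y$ and is positive on the support of $d\zeta$. For large $C'$, the closed form
\[\Omega_X+d\big((\zeta\circ\pi)A\big)+C'\pi^*\kappa\]
tames $J$ on $X$. It equals $\Omega$ over a ball around $y$ which does not depend on $i$. We denote it by $\Omega$ again.

\emph{Step 2: The filling.} This step follows \cite{xz}. As $X$ is simply connected, $\Sigma$ separates it. Let $V$ be the side not containing $F$; it lies over the small ball of Step 1. Since $\Sigma$ is a rational homology sphere, the intersection form of $V$ is nondegenerate. Its classes are orthogonal to $F$, so it is negative definite. By \eqref{class} and Stokes' theorem,
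\[0<\int_V\Omega^2=(2\pi\tau)^2c_1(V)^2\pm c_ir_i^4 ,\]
where $0<c_i\leq C$ and the sign is positive exactly when $V$ lies on the inner side of the sphere. So $V$ lies on the inner side. Moreover $c_1(V)^2$ is either zero or at most $-1/|\Gamma|$. As $r_i^2\ll\tau$, both $c_1$ and $[\Omega]$ vanish in $H^2(V;\arr)$.

\emph{Step 3: Surgery.} Replace $V$ by a ball in $\cee^2/\Gamma$, and take the minimal resolution of the singular point. We obtain a closed symplectic manifold $\hat X$. We give it a tame almost complex structure which is the standard one near the resolution curves $C_1,\dots,C_n$. Here $n\geq1$, each $C_j$ is a smooth rational curve, and $K_{\hat X}\cdot C_j\geq0$.

By Mayer-Vietoris, $b_1(\hat X)=0$ and there are orthogonal splittings
\[
H^2(X)=H^2(X\setminus V)\oplus H^2(V),\qquad H^2(\hat X)=H^2(X\setminus V)\oplus\langle C_1,\dots,C_n\rangle
\]
over $\arr$. By Step 2, the classes $[\Omega]$ and $K_X$ lie in the common summand, so we may regard them as classes on $\hat X$. Then $K_{\hat X}-K_X$ is a combination of the $C_j$.

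On $\hat X$, the class $[\Omega]$ vanishes on the $C_j$ and is positive on every other irreducible pseudoholomorphic curve. To see this, flatten the potential $|z|^2$ on an arbitrarily small neighborhood of the singular point. The class $e$ of an exceptional sphere is represented by a stable pseudoholomorphic curve \cite{mcd}. This curve cannot lie in $\bigcup C_j$, because $K_{\hat X}\cdot e=-1$. Hence $[\Omega]\cdot e>0$.

\emph{Step 4: Counting.} The manifold $\hat X$ contains the symplectic sphere $F$ of square zero. By McDuff's theorem \cite{mcd}, it is a blowup of an $S^2$-bundle over $S^2$ with fiber $F$. So there are orthogonal exceptional classes $e_1,\dots,e_\ell$, all orthogonal to $F$, for which each $F-e_h$ is also exceptional. There is also a rational class $e_0$, orthogonal to them, with
\[e_0^2=0,\qquad e_0\cdot F=1,\qquad K_{\hat X}=-2e_0-2F+\sum_{h\geq1}e_h .\]
Scale so that $[\Omega]\cdot F=2$, and put $p_h=[\Omega]\cdot e_h$. Replacing $e_h$ by $F-e_h$ where necessary, we have $0<p_h\leq1$. Expanding in this basis,
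\[[\Omega]^2+2K_{\hat X}\cdot[\Omega]+8=\sum p_h(2-p_h).\]
The left side has the same value on $X$. There the corresponding sum has at most one term, so it is at most $1$. Hence $\sum p_h\leq1$.

Since $C_j\cdot F=0$, we can write $C_j=dF-\sum b_he_h$ with integers $b_h$. Adjunction and $[\Omega]\cdot C_j=0$ give
\[\sum b_h(b_h-1)+2d=2,\qquad2d=\sum b_hp_h ,\]
and so $\sum b_h(b_h-1+p_h)=2$. Every term of this sum is nonnegative. A term with $|b_h|\geq2$ exceeds $2$, one with $b_h=1$ equals $p_h$, and one with $b_h=-1$ equals $2-p_h$. Since $\sum p_h\leq1$, exactly one $b_h$ equals $-1$, and then $d=0$. So every $C_j$ lies in the span of $e_1,\dots,e_\ell$.

It follows that $K_X=-2e_0-2F+\sum q_he_h$ for some real numbers $q_h$. From $K_X^2=K_X\cdot K_{\hat X}=8-k$ we get
\[\sum q_h^2=\sum q_h=k .\]
The vectors $\sum p_he_h\neq0$ and $\sum q_he_h$ are both orthogonal to all $C_j$. The orthogonal complement of the $C_j$ in the span of the $e_h$ has dimension $\ell-n=k-b_2(V)\leq1$. Therefore $\ell-n=k=1$, and the two vectors are proportional. So all $q_h$ are positive, and $\sum q_h=\sum q_h^2=1$ forces $\ell=1$. This gives $n=0$, a contradiction.
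\end{proof}

\subsection{The Type I Bound}

\begin{prop}\label{typeone}
The function $Q=|Rm|+|H|^2+|\nabla H|$ satisfies $Q\leq C/\tau$.
\end{prop}

\begin{proof}
Suppose not. Choose $T_i\nearrow T$ and points $(x_i,t_i)$ maximizing $(T_i-t)Q$ on $M\times[0,T_i]$, and let $Q_i=Q(x_i,t_i)$. Then $Q_i(T_i-t_i)\to\infty$. By noncollapsing, the flows rescaled by $Q_i$ subconverge to a complete eternal solution with $Q\leq1$, and $Q=1$ at the base point. By Theorem \ref{kahler} it is a nonflat K\"ahler-Ricci flow. By Lemma \ref{kernel} its entropy is bounded below at all scales.

Theorem \ref{bamler} now gives an orbifold soliton, and the parallel complex structure passes to its regular part. By a diagonal argument, this regular part is a limit of the kind considered in Lemma \ref{small}. So is the punctured tangent cone at any singular point. By the second part of that lemma, the soliton is smooth. It is not flat, so by Theorem \ref{list} it contains a rational curve with $c_1>0$. This contradicts the first part.
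\end{proof}

We can now complete the proof of Theorem \ref{main}.

\begin{proof}[Proof of Theorem \ref{main}]
The assumption on the class excludes case (iii). If $\pi$ were an isomorphism, Proposition \ref{schwarz} and $w+2\phi\leq C$ would make the metrics $\omega(t)$ uniformly equivalent. Their torsion potentials are bounded, so the flow would extend past $T$ \cite{bi,js}. Thus $\pi$ is as stated.

By Proposition \ref{typeone}, rescalings at scale $\sqrt\tau$ subconverge smoothly around any sequence of points. The limits are K\"ahler by Theorem \ref{kahler}, so $\tau\sup|H|^2\to0$.

Fix $x$, and let $\nu$ be a terminal kernel obtained from base points $(x,t_i)$. Solve $\Box h=0$ from time $t$ with initial data $d_{g(t)}(x,\cdot)$. The solution stays $1$-Lipschitz, and at time $s$ the geometry is bounded at scale $\sqrt{T-s}$. Comparing with a smoothed distance function, $h(x,s)$ changes by at most $C\sqrt{T-s}$ while $T-s$ is halved. Summing these changes,
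\[\int d_{g(t)}(x,\cdot)\,d\nu_t\leq C\sqrt\tau .\]
The rescaled densities of $\nu$ are bounded and solve a uniformly parabolic equation. They therefore subconverge smoothly to a positive function on any blowup limit $N$ at $x$. By \eqref{finite}, $N$ is a gradient shrinking soliton.

Let $y=\pi(x)$. Compact subsets of $N$ embed in the corresponding set $U$, so $N$ is noncompact. The embeddings induce a map $H_2(N)\to H_2(U)$ which preserves the intersection form and $c_1$. The fiber $\pi^{-1}(y)$ is connected and has area at most $C\tau$. By the monotonicity formula for holomorphic curves, its diameter is at most $C\sqrt\tau$. It therefore lies in the image of a fixed compact subset of $N$, and $H_2(N)\to H_2(U)$ is onto.

We compare with Theorem \ref{list}. If the fiber is a point, then $H_2(U)=0$, so $c_1(N)=0$ and $N$ is flat. If it is a $(-1)$-curve, then $H_2(N)\neq0$ and $N$ has no class of square zero with $c_1=2$, so $N$ is the FIK soliton. If it is a smooth conic, then $H_2(N)\neq0$ and the intersection form vanishes, so $N$ is the cylinder. If it is a singular conic, then $b_2(N)\geq2$, so $N$ is the BCCD soliton.
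\end{proof}

\section{Conclusion}

Outside class VII, pluriclosed flow on a surface becomes K\"ahler at its finite time singularities, and away from extinction it has the same singularity models as K\"ahler-Ricci flow. This contrasts with the behavior at infinite time, where Boling's solutions \cite{bol} retain their torsion in the limit on Hopf and Inoue surfaces.

Two cases are not settled here. On a class VII surface, our arguments are complete once \eqref{hyp} is known. When $[\omega(0)]=2\pi Tc_1(M)$, Theorem \ref{kahler} still applies, but Lemma \ref{small} does not. Del Pezzo surfaces can degenerate to orbifolds, so a Type I bound in that case should need some form of stability in place of our topological argument.

It is also natural to ask whether blowup limits are K\"ahler in higher dimensions. The computation in Lemma \ref{harnack} does not depend on the dimension. The approximation of $\beta$ by holomorphic forms does, because it uses that $(2,0)$-forms on a surface are sections of a line bundle.

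\end{document}
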